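\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\1}{\mathbf{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tP}{\widetilde{\mathcal{P}}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
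\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
\textbf{\Large Rationality of subalgebras of positive density\\ in unitary vertex operator algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 2ex
\noindent
\begin{small}
\textbf{Abstract:}
Let $V$ be a unitary strongly rational vertex operator algebra and $U$ a unitary subalgebra containing the Virasoro element. We prove that $U$ is strongly rational if and only if the quotient of the characters of $U$ and $V$ does not tend to zero as $q\to1$. As a consequence, the commutant of every strongly rational unitary subalgebra of $V$ is strongly rational.
\end{small}

\section{Introduction}
Let $V_L$ be the vertex operator algebra of a positive definite even lattice and $V_L^+$ the subalgebra fixed by a lift of $-1$. Abe \cite{A} proved that $V_L^+$ is rational (see also \cite{DJL} for higher rank). Asymptotically, $V_L^+$ fills one half of $V_L$. We show that for unitary inclusions such a numerical fact already forces rationality. Neither the lattice nor the automorphism is needed.

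A vertex operator algebra is \textit{strongly rational} if it is simple, self-dual, of CFT type, rational and $C_2$-cofinite. We write $Z_V(s)=\Tr_Ve^{-2\pi sL_0}$ for $s>0$.

\begin{theorem}\label{main}
Let $V$ be a unitary strongly rational vertex operator algebra and $U$ a unitary subalgebra containing the Virasoro element. The following are equivalent.

{\rm(1)} $U$ is strongly rational.

{\rm(2)} $U$ is $C_2$-cofinite.

{\rm(3)} The vectors $u(-1)v$ with $u\in U$, $\wt u>0$ and $v\in V$ span a subspace of finite codimension in $V$.

{\rm(4)} $\limsup_{s\to0}Z_U(s)/Z_V(s)>0$.
\end{theorem}

We call the upper limit in (4) the \textit{density} of $U$. When the limit exists, its inverse is the quantum dimension of the $U$-module $V$ in the sense of \cite{DJX}. The main application is the following.

\begin{theorem}\label{coset}
Let $V$ be a unitary strongly rational vertex operator algebra. The commutant of any strongly rational unitary subalgebra of $V$ is strongly rational.
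\end{theorem}

The question of which subalgebras inherit strong rationality has two classical cases. The first is that of the fixed points $V^G$ of a finite group. It was settled for solvable groups by Miyamoto \cite{Mi2} and Carnahan--Miyamoto \cite{CM}. McRae \cite{Mc1} reduced the general case to $C_2$-cofiniteness, which Riesen \cite{R} recently proved using the invariant theory of $G$. The second case is that of commutants, where no group is available. McRae \cite{Mc3} reduced it to $C_2$-cofiniteness as well, but to our knowledge this condition has been verified only for special families, such as those of \cite{ACL}. Theorem \ref{main} treats both cases at once for unitary inclusions, and its hypothesis (4) is necessary. It is the counterpart of Longo's theorem \cite{Lo} that complete rationality of conformal nets passes to subnets of finite index.

Our result falls short of the conjecture recalled in \cite[Section 1.1]{Mc3}, that $U$ is strongly rational whenever $V$ is a finite direct sum of irreducible $U$-modules. We do not prove that such a decomposition implies (3). We also use unitarity throughout, so the nonunitary cases of \cite{R} are not covered.

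The main point is to derive (2) from (4). If $U$ is not $C_2$-cofinite, it has vectors of arbitrarily large weight $N$ orthogonal to $C_2(U)$. We look at these vectors on arcs of length about $N^{-1/2}$ and obtain in the limit a translation invariant state of the fields of $V$ on the real line. Fields of $U$ cannot lower the energy of this state. Some field of $V$ can, because $V$ is $C_2$-cofinite, and by applying it at many distant points we lower the energy as much as we like. Positive density then allows us to return to $U$ at a bounded cost in energy, which is a contradiction.

Several tools come from the theory of conformal nets. The estimate of modes by their commutators goes back to \cite{BS}. The use of diffeomorphisms to turn optimal energy bounds into local ones is due to Carpi, Tanimoto and Weiner \cite{CTW}, and rests on a formula of \cite{FH}. Proposition \ref{PP} is modelled on the Pimsner--Popa inequality \cite{PP}. The study of states on the line was suggested by the uniqueness theorem for thermal states in \cite{CLTW}.

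Section \ref{prel} fixes notation and states the results that we quote. Section \ref{energy} proves energy bounds for $V$, and Section \ref{thermal} converts positive density into an inequality. Section \ref{heavy} contains the estimates for vectors orthogonal to $C_2(U)$. We prove $C_2$-cofiniteness in Section \ref{cofinite} and rationality in Section \ref{rational}. Commutants and fixed points are treated in Section \ref{appl}.

\section{Preliminaries}\label{prel}
In this section we collect what we need on unitary structures, changes of coordinate and modules.

We write $Y(a,z)=\sum a(n)z^{-n-1}$, and $a_n=a(\wt a+n-1)$ for homogeneous $a$. The Virasoro element is $\omega$, its modes are $L_n=\omega_n$, and the central charge is $c$. The letter $C$ denotes constants which may change from line to line.

For unitary vertex operator algebras we follow \cite{DL} and \cite[Section 5]{CKLW}. The scalar product is linear in the second variable, $\Theta$ is the PCT operator, and $v^\dagger=(-1)^{L_0}\Theta v$. For quasi-primary $v$ we have $(v_n)^*=(v^\dagger)_{-n}$, and the vectors $L_{-1}^kv$ with $v$ quasi-primary span $V$. A subalgebra is \textit{unitary} if it is stable under $\Theta$ and $L_1$.

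From now on $V\neq\C\1$ and $U$ are as in Theorem \ref{main}, and $p$ is the density of $U$. Then $U$ is simple and self-dual, and $V$ is an orthogonal sum of irreducible $U$-modules. The orthogonal projection $E$ onto $U$ commutes with the vertex operators of $U$. By skew symmetry,
\begin{equation}\label{EYE}
EY(v,z)E=Y(Ev,z)E\qquad(v\in V).
\end{equation}
Since $V$ is $C_2$-cofinite and is a sum of highest weight modules for the Virasoro algebra, \cite{KL} gives a finite set $\cS$ of strong generators consisting of $\omega$ and primary vectors of positive weight. We choose them with $x^\dagger=x$.

Let $w(\tau)$ be holomorphic with $w'\ne0$, and let $A_w(\tau)$ be the change of coordinate operator on $V$ attached to $\zeta\mapsto w(\tau-i\zeta)-w(\tau)$ (see \cite{H1}). It is invertible and built from the $L_n$ with $n\geq0$, so it commutes with $E$. Set
\[
v^w(\tau)=Y(A_w(\tau)v,w(\tau)).
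\]
The vacuum correlation functions of these fields do not change if $w$ is composed with a M\"obius transformation. For homogeneous $v_1,\dots,v_n$ put $d=\sum\wt v_j$ and $\Delta(\tau)=\prod_{j<k}(i\tau_j-i\tau_k)^{\wt v_j+\wt v_k}$, and define $v_\alpha$ for $\alpha\in\Z_{\geq0}^n$ by
$\Delta(\tau)Y(v_1,i\tau_1)\cdots Y(v_n,i\tau_n)\1=\sum v_\alpha(i\tau)^\alpha$.
Then $\wt v_\alpha=d+|\alpha|-\deg\Delta$, and associativity reads
\begin{equation}\label{OPE}
\Delta(\tau)\,v_1^w(\tau_0+\tau_1)\cdots v_n^w(\tau_0+\tau_n)=\sum_\alpha v_\alpha^w(\tau_0)(i\tau)^\alpha
\end{equation}
for analytically continued matrix coefficients. The $v_\alpha$ obtained from elements of $\cS$ span $V$.

For $w=e^{it}$ we simply write $v(t)$. Thus $v(t)=e^{itL_0}v(0)e^{-itL_0}$, and products converge for $\im t_1<\dots<\im t_n$. For $x\in\cS$ and $w=e^{i\gamma}$ we have
\begin{equation}\label{cov}
x(t)=\sum_nx_ne^{-int}-\delta_{x,\omega}\frac c{24},\qquad
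x^w(\tau)=\gamma'(\tau)^{\wt x}x(\gamma(\tau))-\delta_{x,\omega}\frac c{12}\{\gamma,\tau\},
\end{equation}
where $\{\gamma,\tau\}$ is the Schwarzian derivative. By \eqref{OPE} and \eqref{cov}, $v^w(\tau)^*=(v^\dagger)^w(\tau)$ along any horizontal line on which $|w|=1$.

We use three standard facts of function theory.
\begin{itemize}
\item[(F1)] Holomorphic functions bounded by a common function with locally integrable logarithm are locally uniformly bounded. This is the submean inequality for $\log|f|$.
\item[(F2)] A holomorphic function on a connected local wedge with real edge, bounded by a negative power of the distance to the boundary, has a distribution boundary value. The function is zero if this boundary value vanishes on an open set. Under a common bound, boundary values commute with limits.
\item[(F3)] A norm bound for a product multiplied by $\Delta$, proved when the $\im\tau_j$ are distinct, holds without this restriction. This follows from locality and Fatou's lemma.
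\end{itemize}

Finally we state the two theorems on modules that we quote.

\begin{theorem}\label{quoteV}
Let $M^0=V,M^1,\dots,M^r$ be the irreducible modules of a unitary strongly rational vertex operator algebra $V$.

{\rm(1) (\cite{Z}, \cite{H2})} The $n$-point trace functions of the $M^j$ converge and extend meromorphically to the torus. Exchanging the periods transforms them by a constant symmetric matrix $(S_{ij})$, whose square is charge conjugation and which has $S_{00}\ne0$.

{\rm(2) (\cite{O})} Every $M^j$ is unitarizable. In particular its lowest weight is positive for $j\neq0$.
\end{theorem}

\begin{theorem}\label{quoteU}
Let $U$ be a simple, self-dual, $C_2$-cofinite vertex operator algebra of CFT type, and $\mathcal C$ its braided tensor category of grading-restricted generalized modules {\rm\cite{H3}}.

{\rm(1) (\cite[Theorem 1.3]{Mc4})} $\mathcal C$ is rigid.

{\rm(2) (\cite{Mc2})} Suppose that $\mathcal C$ is rigid and that $U$ is a subalgebra of a strongly rational $V$ with the same Virasoro element. If $U$ is a direct summand of the $U$-module $V$ and $\dim_{\mathcal C}V\neq0$, then $U$ is strongly rational.
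\end{theorem}

The references \cite{O} and \cite{Mc4} are recent preprints. From \cite{O} we use only the positivity of the lowest weights, which is classical for lattice vertex operator algebras and for affine ones of positive integral level. We do not use \cite{Mc4} in the proof of $C_2$-cofiniteness.

\section{Energy bounds for $V$}\label{energy}
In this section we bound the fields of $V$ by the power of $L_0$ that their weight predicts. Let $\Pi_M$ be the projection onto $\bigoplus_{n\leq M}V_n$, and write $\|T\|_M=\|\Pi_MT\Pi_M\|$.

\begin{proposition}\label{optimal}
For homogeneous $v\in V$ there is $C$ such that $\|Y(v,1)\|_M\leq CM^{\wt v}$ for all integers $M\geq1$.
\end{proposition}
\begin{proof}
Let $\mu$ be the smallest number $\geq M$ such that $\|\sum_{n=0}^Mc_nx_n\|_M\leq\mu^{\wt x}$ for all $x\in\cS$ and all $|c_n|\leq1$. Taking adjoints gives the same bound for the modes $x_{-n}$. All constants below are independent of $M$.

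We first show by induction on the weight that
\begin{equation}\label{mu}
\|Y(v,1)\|_M\leq C\mu^{\wt v}.
\end{equation}
We may take $v=x(-k-1)b$ with $k\ge0$, $b$ homogeneous and $x\in\cS$ of weight $d$. Moving finitely many modes in the normally ordered product gives
\[
Y(v,1)=\sum_{n\leq0}\binom{-n-d}kx_nY(b,1)+Y(b,1)\sum_{n>0}\binom{-n-d}kx_n+Y(v',1),
\]
where $v'$ is a combination of the vectors $x(j)b$, $j\geq0$, of lower weight. We have $\Pi_Mx_n=\Pi_Mx_n\Pi_M$ for $n\leq0$ and $x_n\Pi_M=\Pi_Mx_n\Pi_M$ for $n>0$, and only $|n|\leq M$ contributes. So the first two terms are bounded by $CM^k\mu^{d+\wt b}$, which proves \eqref{mu}. By rotating and integrating we get $\|\sum h_nv_n\|_M\leq C\|h\|_{L^1}\mu^{\wt v}$ for every trigonometric polynomial $h=\sum h_ne^{int}$.

Let $x\in\cS$ have weight $d$. By skew symmetry, $x(0)x$ is a combination of the $L_{-1}^jx(j)x$ with $j\geq1$. Hence there are polynomials $p_j$ of degree at most $j$ with
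\begin{equation}\label{comm}
[x_k,x_{-l}]=\sum_{j=1}^{2d-1}p_j(k,l)\,(x(j)x)_{k-l}.
\end{equation}
Let $1\le m\leq M$ and $B=\sum_{m\leq n<2m}c_nx_n$ with $|c_n|\leq1$, and put $f=\sum_{m\leq n<2m} c_ne^{int}$. In $[B,B^*]$ the field of $x(j)x$ is integrated against a combination of the $f^{(\alpha)}\overline{f^{(\beta)}}$ with $\alpha+\beta\leq j$. These have $L^1$-norm at most $Cm^{j+1}$, so $\|[B,B^*]\|_M\leq Cm^2\mu^{2d-2}$. Since $B$ lowers weights by at least $m$, for $l\leq M$ we have
\[
\|B\Pi_l\|^2\leq\|B^*\Pi_{l-m}\|^2\leq\|B\Pi_{l-m}\|^2+\|[B,B^*]\|_M .
\]
Thus $\|B\|_M^2\leq CMm\mu^{2d-2}$. Summing over $m=1,2,4,\dots$ gives $\|\sum_{n=1}^Mc_nx_n\|_M\leq CM\mu^{d-1}$.

The same bound holds for $x_0$. This is clear for $x=\omega$. For primary $x$, take $n=M+1$ and unit vectors $\xi,\eta\in\Pi_MV$. Then
\[
dn\la\eta,x_0\xi\ra=\la\eta,[L_n,x_{-n}]\xi\ra=\la L_{-n}\eta,x_{-n}\xi\ra .
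\]
Here $\|L_{-n}\eta\|^2\leq Cn^3$, and $\|x_{-n}\xi\|^2\leq Cn\mu^{2d-2}$ by \eqref{comm}. So $\|x_0\|_M\le CM\mu^{d-1}$.

If $\mu>M$, then minimality gives $\mu^d\leq CM\mu^{d-1}$ for some $x\in\cS$. Therefore $\mu\leq CM$, and \eqref{mu} completes the proof.
\end{proof}

A dyadic decomposition of the spectrum of $1+\sigma L_0$ now gives, with $m=\wt v+1$,
\begin{equation}\label{point}
\sigma^{\wt v}\|(1+\sigma L_0)^{-m}v(t)(1+\sigma L_0)^{-m}\|\leq C\qquad(t\in\R,\ 0<\sigma\leq1).
\end{equation}
Let $\overline V$ be the Hilbert completion of $V$ and $V^\infty$ the Fr\'echet space of smooth vectors for $L_0$. A \textit{symbol} is a linear combination of tuples $a=(v_1,\dots,v_n;f)$ with $v_j$ homogeneous and $f\in C_c^\infty(\R^n)$. Symbols form a unital $*$-algebra, which acts on $V^\infty$ at scale $s$ by
\[
a_s=s^d\int v_1(s\tau_1)\cdots v_n(s\tau_n)f(\tau)\,d\tau .
\]
Put $\|f\|_{(m)}=\sum_{|\alpha|\leq m}\int|\partial^\alpha f|$. For given $v_j$ and $f$ supported in a given compact set, there are $C$ and $m$ with
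\begin{equation}\label{smeared}
\|a_\sigma\xi\|\leq C\|f\|_{(m)}\|(1+\sigma L_0)^m\xi\|\qquad(\xi\in V^\infty,\ 0<\sigma\leq1).
\end{equation}
Indeed, commuting a smeared field with $\sigma L_0$ differentiates its test function. So powers of $1+\sigma L_0$ can be moved to the right in \eqref{point}, which gives \eqref{smeared} for products of functions of one variable. A general $f$ is expanded in a Fourier series.

For an open arc $I$, let $\cP(I)$ be the algebra spanned by the $a_1$ with $f$ supported in $I^n$. Algebras of disjoint arcs commute. As $V$ is energy bounded, each orientation preserving diffeomorphism $\gamma$ of $\R/2\pi\Z$ is implemented by a unitary operator $D_\gamma$ which preserves $V^\infty$ and satisfies
\begin{equation}\label{diffeo}
D_\gamma x(t)D_\gamma^*=x^w(t)\qquad(x\in\cS,\ w=e^{i\gamma})
\end{equation}
in the sense of distributions (see \cite[Section 6]{CKLW} and \cite{FH}).

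\section{The high temperature limit}\label{thermal}
In this section we assume $p>0$ and turn this assumption into an inequality between correlation functions. We let $s\to0$ along a sequence on which $Z_U/Z_V\to p$.

Put $\rho=e^{-2\pi sL_0}/Z_V(s)$ and $w(\tau)=(i-e^\tau)/(i+e^\tau)$. The map $w$ sends $\R$ onto the arc $I=(0,\pi)$, the line $\R+i\pi$ onto $J=(-\pi,0)$, and the strip between them onto the unit disc. For a symbol $a$ define
\[
a^+=\int v_1^w(\tau_1)\cdots v_n^w(\tau_n)f(\tau)\,d\tau,\qquad
a^-=\int v_n^w(\tau_n+i\pi)\cdots v_1^w(\tau_1+i\pi)f(\tau)\,d\tau .
\]
The first map is a $*$-homomorphism onto $\cP(I)$, and the second is a $*$-antihomomorphism onto $\cP(J)$.

In the variable $\tau=t/s$, traces against $\rho$ live on the torus with periods $2\pi/s$ and $2\pi i$. By Theorem \ref{quoteV} (1) they are combinations of traces over the $M^j$ in the coordinate $e^\tau$, with $q=e^{-2\pi/s}$. By Theorem \ref{quoteV} (2) only the vacuum vector survives as $s\to0$. Hence
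\begin{equation}\label{limit}
s^d\Tr\bigl(\rho\,v_1(s\tau_1)\cdots v_n(s\tau_n)\bigr)\longrightarrow\la\1,v_1^w(\tau_1)\cdots v_n^w(\tau_n)\1\ra
\end{equation}
as meromorphic functions, locally uniformly once the poles are cleared.

\begin{lemma}\label{traces}
Let $a,b$ be symbols and $B$ a bounded operator commuting with $L_0$.

{\rm(1)} $\Tr(B\rho^{1/2}a_s\rho^{1/2}b_s)-\Tr(B\rho)\la\1,b^-a^+\1\ra\to0$. This holds along any sequence $s\to0$.

{\rm(2)} $\Tr(E\rho^{1/2}a_sE\rho^{1/2}b_s)\to p\la\1,b^-Ea^+\1\ra$.
\end{lemma}
\begin{proof}
(1) For $B=1$ this follows from \eqref{limit}, because $\rho^{1/2}v(s\tau)=v(s(\tau+i\pi))\rho^{1/2}$. In general the first trace is the Hilbert--Schmidt product of $B^*\rho^{1/2}$ and $a_s\rho^{1/2}b_s$. It is unchanged if $a$ and $b$ are translated by the same real number $r$. So we may replace $a_s\rho^{1/2}b_s$ by its average over $0\leq r\leq T$.

By the case $B=1$, the distance from this average to $\la\1,b^-a^+\1\ra\rho^{1/2}$ converges to the distance from the corresponding average of $b^-a^+\1$ to its vacuum component. Translations of $\tau$ act on $\overline V$ by the one-parameter M\"obius group preserving $I$, which fixes only the multiples of $\1$. By the mean ergodic theorem the last distance tends to $0$ as $T\to\infty$.

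(2) Let $a$ and $b$ involve $v_1,\dots,v_n$ and $v_1',\dots,v_l'$. Put
\[
\Psi_s(\tau)=s^d\Delta(\tau)\rho^{1/4}v_1(s\tau_1)\cdots v_n(s\tau_n)\rho^{1/4}\qquad(|\im\tau_j|<\pi/2),
\]
and define $\Delta'$ and $\Psi'_s(\tau')$ likewise from the $v_j'$. The squared Hilbert--Schmidt norms of these operators are trace functions with cleared poles. They are locally uniformly bounded by \eqref{limit} and (F3). So the functions $\Tr(E\Psi_s(\tau)E\Psi'_s(\tau'))$ form a normal family. We claim that they converge to the analytic continuation of
\begin{equation}\label{kernel}
p\,\Delta(\tau)\Delta'(\tau')\la\1,v_l'^{\,w}(\tau'_l+i\pi)\cdots v_1'^{\,w}(\tau_1'+i\pi)\,E\,v_1^w(\tau_1)\cdots v_n^w(\tau_n)\1\ra .
\end{equation}
This function is holomorphic when all imaginary parts lie in $(0,\pi/2)$, since the unit circle then separates the two groups of points.

Suppose first that $n=l=1$ and $v_1,v_1'\in U$. Then one factor $E$ can be dropped from the trace. By (1) the claim holds after smearing over real points, and hence everywhere. In general, compare Taylor coefficients at the point where all variables equal $i\pi/4$. By \eqref{EYE} and \eqref{OPE}, on both sides they are the functions just treated for the pairs $(Ev_\alpha,Ev'_\beta)$. This proves the claim. Dividing by $\Delta\Delta'$ and taking boundary values gives (2).
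\end{proof}

\begin{proposition}\label{PP}
For $\psi\in U$ and finitely many $a_k\in\cP(I)$ and $b_k\in\cP(J)$,
\[
\sum_{k,l}\la b_l^*b_k\psi,E\,a_k^*a_l\psi\ra\geq p\,\Bigl\|\sum_ka_kb_k\psi\Bigr\|^2 .
\]
\end{proposition}
\begin{proof}
Let first $\psi=\1$, and write the assertion as $X\geq pY$. Choose symbols with $\hat a_k^+=a_k$ and $\hat b_k^-=b_k$, and consider the Hilbert--Schmidt operators
\[
\xi=\sum_k(\hat a_k)_sE\rho^{1/2}(\hat b_k)_s,\qquad\eta=\sum_k(\hat a_k)_s\rho^{1/2}(\hat b_k)_s .
\]
By Lemma \ref{traces}, $\|\xi\|^2\to pX$, $\|\eta\|^2\to Y$ and $\la\xi,\eta\ra\to pY$. Thus $X\geq0$ and $p^2Y^2\leq pXY$, so $X\geq pY$.

Next replace $b_k$ by $b_ku$, where $u\in\cP(J)$ is built from fields of $U$. Since $u$ and $u^*$ commute with $E$ and $\cP(I)$, we obtain the assertion for the vector $u\1$. These vectors are dense in $EV^\infty$ by the Reeh--Schlieder argument: a continuous functional which kills them kills all products of fields of $U$ applied to $\1$, by (F2). Both sides of the assertion are continuous on $V^\infty$.
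\end{proof}

\begin{remark}\label{positive}
Consider the Hilbert--Schmidt operators $s^{\wt v+\wt v'}v(s\tau)E\rho^{1/2}v'(s\tau')$ with $\im\tau$ and $-\im\tau'$ in $(0,\pi/2)$. Their scalar products converge to \eqref{kernel} with $n=l=2$, divided by $\Delta\Delta'$. This function is therefore a positive definite kernel. It is invariant under real translations, which thus act by a unitary group on its Hilbert space.
\end{remark}

\section{Vectors orthogonal to $C_2(U)$}\label{heavy}
In this section and the next we suppose that $U$ is not $C_2$-cofinite. For infinitely many $N$ there is then a unit vector $\psi=\psi_N\in U_N$ orthogonal to $C_2(U)$. Taking adjoints, first for quasi-primary $u$, we find
\begin{equation}\label{level}
u_n\psi=0\qquad(u\in U\text{ homogeneous},\ n>\wt u).
\end{equation}
In particular $L_n\psi=0$ for $n\geq3$. Put $s=N^{-1/2}$ and $K=s(L_0-N)$. Our aim here is to bound the correlation functions in $\psi$ at scale $s$, uniformly for large $N$.

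Choose a Schwartz function $G_0$ without real zeros whose Fourier transform is supported in $[-\frac12,\frac12]$. A generic imaginary translate of any nonzero Schwartz function with such a Fourier transform will do. Put $G=|G_0|^2$ on $\R$. Then $G$ is entire and $\int G'^2/G<\infty$. Define
\[
g(t)=s\sum_{j\in\Z}G\Bigl(\frac{t-2\pi j/3}s\Bigr),\qquad\gamma(t)=\sigma\int_0^t\frac{dt'}{g(t')},
\]
where $\sigma$ is determined by $\gamma(2\pi)=2\pi$. The function $g$ is a positive trigonometric polynomial of degree at most $1/s$ with coefficients $O(s^2)$, and its harmonic mean is $\sigma=O(s^2)$. Its frequencies are multiples of $3$, so that $\psi$ is a lowest weight vector for the Virasoro modes that occur.

By \eqref{cov} and \eqref{diffeo},
\[
D_\gamma\Bigl(\frac1{2\pi}\int_0^{2\pi}g(t)\omega(t)\,dt\Bigr)D_\gamma^*=\sigma L_0-\frac{c\sigma}{24}-\frac c{48\pi}\int_0^{2\pi}\frac{g'^2}g\,dt .
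\]
The last integral is at most $3\int G'^2/G$ by the Cauchy--Schwarz inequality. So for a suitable constant $r_0$ independent of $N$,
\begin{equation}\label{H}
H:=\frac1{2\pi}\int_0^{2\pi}g(t)\omega(t)\,dt+r_0=D_\gamma^*(\sigma L_0+r_N)D_\gamma,\qquad1\leq r_N\leq C .
\end{equation}

\begin{lemma}\label{moments}
{\rm(1)} $\|H^k\psi\|\leq(Ck)^k$ for all $k\geq1$, with $C$ independent of $k$ and $N$. Hence $\|e^{\varepsilon_0H}\psi\|\leq C$ for some $\varepsilon_0>0$.

{\rm(2)} The vector $H^k\psi-\la\psi,H^k\psi\ra\psi$ lies in the subspace $K>0$. For $0<\varepsilon\le 1$ its component in $0<K\leq\varepsilon$ has norm at most $C_k\varepsilon^{1/2}$.
\end{lemma}
\begin{proof}
For $f=\sum_{n\in3\Z}f_ne^{int}$ put $L(f)=\sum f_nL_n$ and $|f|=s^{-1}\sum|f_n|+s^{-2}\max|f_n|$. Then $|g|\leq C$, and $H-L(g)$ is a bounded scalar. If $f$ and $h$ have degrees at most $m/s$ and $m'/s$, the Virasoro relations give
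\begin{equation}\label{bracket}
[L(f),L(h)]=L(b)+\lambda,\qquad|b|\leq(m+m')|f||h|,\quad|\lambda|\leq c\min(m,m')^3|f||h|,
\end{equation}
where $b$ has degree at most $(m+m')/s$. We claim that if $f_j$ has degree at most $m_j/s$, with $m_j\geq1$ and $\sum m_j\leq m$, then
\begin{equation}\label{ward}
|\la\psi,L(f_1)\cdots L(f_k)\psi\ra|\leq\bigl((5+c)m\bigr)^k\prod_jm_j|f_j| .
\end{equation}
We use induction on $k$. Choose $i$ with $m_i$ minimal. Move the modes $L_n$ of $L(f_i)$ to the right if $n\geq0$ and to the left if $n<0$. On reaching $\psi$ they give a scalar of modulus at most $|f_i|$. The commutator with $L(f_j)$ is estimated by \eqref{bracket} and the induction hypothesis, using
\[
(m_i+m_j)^2\leq4m_j\cdot m_im_j,\qquad m_i^3\leq m_j\cdot m_im_j .
\]
Summing over $j$ costs a factor at most $1+4m+cm$. This proves \eqref{ward}, and (1) follows.

For (2), move all $L_n$ with $n\geq0$ to the right. Then $H^k\psi$ becomes a combination of $\psi$ and vectors $L(f_1)\cdots L(f_l)\psi$ with $l\geq1$, where the $f_j$ have only negative frequencies. The number of terms, the coefficients and the $|f_j|$ are bounded in $N$. The component in $0<K\leq\varepsilon$ is unchanged if we delete the frequencies below $-\varepsilon/s$ from each $f_j$. In the squared norm of such a truncated vector, move $L(f_1)^*$ to the right. By \eqref{bracket} and \eqref{ward}, every resulting term is $O(\varepsilon)$.
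\end{proof}

Put $y_N(\tau)=\gamma(s\tau)/\sigma$. Since $g(s\tau)/s\to G(\tau)$ locally uniformly on $\C$, the functions $y_N$ converge to $y(\tau)=\int_0^\tau d\tau'/G(\tau')$ near $\R$. Choose a domain $\mathcal O=\{|\im\tau|<\varepsilon(\re\tau)\}$, with $\varepsilon(\cdot)$ positive and continuous, on which $G\neq0$, $y$ is injective and $|\im y|<\varepsilon_0/2$. By \eqref{diffeo},
\begin{equation}\label{rescale}
D_\gamma\,s^{\wt x}x(s\tau)\,D_\gamma^*=y_N'(\tau)^{\wt x}\sigma^{\wt x}x(\sigma y_N(\tau))-\delta_{x,\omega}\frac c{12}\{y_N,\tau\}\qquad(x\in\cS).
\end{equation}

\begin{lemma}\label{bounds}
Let $x_1,\dots,x_n\in\cS$. The following hold uniformly for large $N$.

{\rm(1)} For a symbol $a=(x_1,\dots,x_n;f)$ there are $C,m$ with $\|a_s\xi\|\leq C\|H^m\xi\|$ for all $\xi\in V^\infty$.

{\rm(2)} There are $C,m$ such that for all real $t_1,\dots,t_n$ and all Schwartz functions $f$,
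\[
\Bigl\|s^d\int x_1(t_1+s\tau_1)\cdots x_n(t_n+s\tau_n)f(\tau)\,d\tau\ \psi\Bigr\|\leq C\|f\|_{(m)} .
\]

{\rm(3)} The function $s^d\Delta(\tau)\la\psi,x_1(s\tau_1)\cdots x_n(s\tau_n)\psi\ra$ is bounded on each compact subset of $\mathcal O^n$.
\end{lemma}
\begin{proof}
(1) follows from \eqref{smeared}, \eqref{H} and \eqref{rescale}. For $f$ supported in a fixed compact set the constant is $O(\|f\|_{(m)})$.

(2) By a partition of unity and Fourier expansion we may assume that $f$ is a product of functions of one variable supported in $[-1,1]$. Group together the factors whose arcs are linked by overlaps. The operator becomes a product $b_1\cdots b_r$, where each $b_j$ is localized in an arc of length at most $2ns$ and commutes with the others and their adjoints. We have
\[
\|b_1\cdots b_r\psi\|^2\leq\|b_1^*b_1\psi\|\,\|(b_2^*b_2)\cdots(b_r^*b_r)\psi\| .
\]
By induction on $r$, allowing longer products, it suffices to treat one group. As $\psi$ is an eigenvector of $L_0$, we may rotate this group to $t=0$. Now apply (1) and Lemma \ref{moments} (1).

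(3) The vector $\xi=D_\gamma\psi$ satisfies $\|e^{\varepsilon_0\sigma L_0}\xi\|\leq C$. For $\eta,\eta'\in V$ consider
\[
\sigma^d\Delta(y)\la\eta',x_1(\sigma y_1)\cdots x_n(\sigma y_n)\eta\ra
\]
on a bounded part of $\{|\im y_j|<\varepsilon_0/2\}$. For small $\sigma$ it is holomorphic there. Order the factors by their imaginary parts and apply \eqref{point}. This bounds the function by
\[
C\|e^{\varepsilon_0\sigma L_0}\eta\|\,\|e^{\varepsilon_0\sigma L_0}\eta'\|\prod_{j<k}|\im(y_j-y_k)|^{-m}.
\]
By (F1) the last product can be dropped on compact sets. By continuity, the holomorphy and the bound extend to $\eta=\eta'=\xi$.

At distinct real points, \eqref{rescale} expresses the function in (3) through these functions at $y_j=y_N(\tau_j)$. The identity extends analytically. Its coefficients are polynomials in $y_N'(\tau_j)$, $\{y_N,\tau_j\}$, $\tau_j-\tau_k$ and $(\tau_j-\tau_k)/(y_j-y_k)$, all of which are bounded on compact subsets of $\mathcal O^n$.
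\end{proof}

\section{$C_2$-cofiniteness of $U$}\label{cofinite}
In this section we let $N\to\infty$ and reach a contradiction when $p>0$.

Limits in $N$ are taken along a fixed free ultrafilter. Bounded sequences in $\overline V$, modulo null sequences, form a Hilbert space $\mathcal K$. The operators $E$ and $F(K)$, for bounded $F$, act on $\mathcal K$ and commute. Let $\Omega\in\mathcal K$ be the class of $(\psi_N)$.

Let $\tP$ be the $*$-algebra spanned by the sequences of operators in Lemma \ref{bounds} (2), with $f$ and $t_j\in\frac{2\pi}3\Z$ independent of $N$. We identify sequences which agree for large $N$. Let $\cP$ be the subalgebra in which all $t_j=0$. Let $\cP_+$ and $\cP_-$ be its subalgebras in which $f$ has compact support in $(0,\infty)^n$ and $(-\infty,0)^n$ respectively. Then $H\in\tP$, and $\cP_+$ commutes with $\cP_-$.

By Lemma \ref{bounds} (2) each $a\in\tP$ defines a vector $a\Omega$, and $\tP$ acts on $\tP\Omega$. Let $\cH\subset\tH$ be the closures of $\cP\Omega$ and $\tP\Omega$. The automorphisms $\alpha_r(a)=e^{irK}ae^{-irK}$ translate the test functions. So $e^{irK}$ restricts to a strongly continuous group $e^{irP}$ on $\tH$ preserving $\cH$. The operators $K$ and $P$ agree on the core $\tP\Omega$, and hence $F(K)=F(P)$ on $\tH$ for $F\in C_0(\R)$. Let $P_0$ be the projection onto $\ker P$.

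Let $\mathcal O_+$ be the upper half of $\mathcal O$. For $x_j\in\cS$ and $\tau\in\mathcal O_+^n$ consider
\[
\Phi_N(\tau)=s^d\Delta(\tau)x_1(s\tau_1)\cdots x_n(s\tau_n)\psi .
\]
Lemma \ref{bounds} (3) for $2n$ points and (F3) give $\|\Phi_N(\tau)\|\leq C\prod(\im\tau_j)^{-m}$, with $C$ uniform on compact subsets of $\mathcal O^n$. So the $\Phi_N$ define a holomorphic function $\Phi$ with values in $\mathcal K$. The boundary values of $\Phi/\Delta$ are the vectors $a\Omega$ with $a\in\cP$ of compact support.

By \eqref{OPE}, the Taylor coefficients of $\Phi_N$ at $(\tau,\dots,\tau)$ are the vectors $i^{|\alpha|}s^{\wt v_\alpha}v_\alpha(s\tau)\psi$. Cauchy's estimates and real translation therefore give, for every homogeneous $v\in V$,
\begin{equation}\label{vector}
\|s^{\wt v}v(s\tau)\psi\|\leq C(\im\tau)^{-m}\qquad(0<\im\tau\leq\varepsilon_1),
\end{equation}
with $\varepsilon_1>0$ fixed. We denote the corresponding vector of $\mathcal K$ by $v(\tau)\Omega$.

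\begin{lemma}\label{ground}
{\rm(1)} $\cP_-\Omega$ is dense in $\cH$, and $\cH$ is the closed span of the values of the functions $\Phi$.

{\rm(2)} $E$ vanishes on the spectral subspace $P<0$ of $\cH$.
\end{lemma}
\begin{proof}
By (F2), a vector of $\mathcal K$ orthogonal to $\cP_-\Omega$ is orthogonal to all values of all $\Phi$. A vector with the latter property is orthogonal to $\cP\Omega$. This proves (1).

Let $F$ be continuous with compact support in $(-\infty,0)$. By \eqref{EYE}, the Taylor coefficients of $E\Phi_N$ at a diagonal point are multiples of $(Ev_\alpha)(s\tau)\psi$. By \eqref{level} this vector lies in $K\geq-s\wt v_\alpha$, so $F(K)$ kills it for large $N$. Thus every Taylor coefficient of $F(K)E\Phi$ vanishes. Hence $EF(P)\Phi=0$, and (2) follows from (1).
\end{proof}

The next lemma is the place where we need $\omega$ to be nilpotent in $V/C_2(V)$.

\begin{lemma}\label{negative}
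The spectral subspace $P<0$ of $\cH$ is nonzero.
\end{lemma}
\begin{proof}
For homogeneous $v$ put $\ell(v)=\lim s^{\wt v}\la\psi,v(0)\psi\ra=\la\Omega,v(\tau)\Omega\ra$. The choice of $s$ gives $\ell(\omega)=1$. For homogeneous $u,v$ consider
\[
f_N(\zeta)=s^{\wt u+\wt v}\la\psi,u(0)v(s\zeta)\psi\ra .
\]
It is meromorphic, with poles only in $\frac{2\pi}s\Z$. By \eqref{vector} and locality, $|f_N(\zeta)|\leq C|\im\zeta|^{-m}$ for $0<|\im\zeta|\leq2\varepsilon_1$. By (F1) the limit $f$ is holomorphic on this strip minus $0$, and it is bounded for $|\im\zeta|\leq\varepsilon_1$, $|\zeta|\geq1$. Its Laurent series is $\sum_n\ell(v(n)u)(i\zeta)^{-n-1}$.

Suppose that $P\geq0$ on $\cH$, and put $\varepsilon=\varepsilon_1/2$. On the line $\im\zeta=2\varepsilon$ we have
\[
f(\zeta)=\la u^\dagger(i\varepsilon)\Omega,e^{i(\zeta-2i\varepsilon)P}v(i\varepsilon)\Omega\ra .
\]
This formula continues $f$ to a bounded holomorphic function above the line. Exchanging $u$ and $v$ does the same below the opposite line. So $f$ is holomorphic on $\C\setminus\{0\}$ and bounded at infinity. It follows that $\ell(v(-2)u)=0$ and
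\[
\ell(v(-1)u)=f(i\infty)=\la u^\dagger(i\varepsilon)\Omega,P_0v(i\varepsilon)\Omega\ra .
\]
In particular $\ell(u(-1)u)\geq|\ell(u)|^2$ if $u^\dagger=u$.

Define $u^0=\omega$ and $u^{k+1}=u^k(-1)u^k$. These vectors are fixed by $\Theta$ and have even weight, so $\ell(u^k)\geq1$ for all $k$. But $u^k\in C_2(V)$ for large $k$, and $\ell$ vanishes on $C_2(V)$. This is a contradiction.
\end{proof}

By Lemma \ref{negative} we can choose $a_0\in\cP$ with compactly supported test function, $\delta>0$ and a Schwartz function $h$ such that
\[
a=\int h(r)\alpha_r(a_0)\,dr\in\cP
\]
lowers $K$ by at least $\delta$ and satisfies $a\Omega\neq0$. Put $\Lambda_T=T^{-1}\int_T^{2T}\alpha_r(a^*a)\,dr$.

We shall repeatedly use the following consequence of Lemma \ref{bounds} (2). A product of a fixed number of translates of fixed elements of $\tP$, applied to $\Omega$, is bounded uniformly in the translations. Cutting off the test function of one factor far from its center changes this vector by a uniformly small amount. So, up to errors which tend to zero as $r,T\to\infty$, we may treat $\alpha_r(a)$ and $\Lambda_T$ as elements of $\cP_+$. In the same way we may commute distant translates past fixed elements of $\tP$.

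\begin{lemma}\label{infinity}
There is a bounded positive operator $\Lambda$ on $\tH$, preserving $\cH$ and commuting with $P$, such that $\Lambda\Omega\neq0$ and
\[
\lim_{T\to\infty}b\Lambda_T^kb'\Omega=\Lambda^kbb'\Omega\qquad(b,b'\in\tP,\ k\geq0).
\]
For bounded Borel $F$ and $\xi,\eta\in\tP\Omega$ we have $\la b^*\xi,F(\Lambda)\eta\ra=\la\xi,F(\Lambda)b\eta\ra$.
\end{lemma}
\begin{proof}
By the mean ergodic theorem $\Lambda_T\Omega\to P_0a^*a\Omega$. The inequality $\|b\xi\|^2\leq\|\xi\|\,\|b^*b\xi\|$ shows that $b\Lambda_T\Omega$ is Cauchy as well. So $\Lambda_T$ converges strongly on $\tP\Omega$ to a positive operator $\Lambda$. It commutes with translations, maps $\cP\Omega$ into $\cH$, and has $\la\Omega,\Lambda\Omega\ra=\|a\Omega\|^2>0$.

To see that $\Lambda$ is bounded, fix $\xi=b\Omega$. For $e\in\tP$ put
\[
\nu(e)^2=\lim_{T\to\infty}\frac1T\int_T^{2T}\|\alpha_r(e)\xi\|^2dr=\la b^*b\Omega,P_0e^*e\Omega\ra .
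\]
This is a translation invariant seminorm, continuous in the test functions. By Lemma \ref{bounds} (1), $\nu(a)\leq\|h\|_{L^1}\nu(a_0)\leq C\nu(H^m)$ with $C$ and $m$ independent of $\xi$. By Lemma \ref{moments} (2), $P_0H^{2m}\Omega=\|H^m\Omega\|^2\Omega$. Therefore $\la\xi,\Lambda\xi\ra=\nu(a)^2\leq C\|\xi\|^2$.

The vectors $\Lambda_T^k\xi$ are bounded, and $\la\eta,\Lambda_T^k\xi\ra=\la\Lambda_T\eta,\Lambda_T^{k-1}\xi\ra$. By induction they converge weakly to $\Lambda^k\xi$. The case $2k$ shows that their norms converge, so the convergence is strong. Commuting $\Lambda_T$ past $b$ gives the stated limit. The last assertion follows for polynomials $F$, and then for bounded Borel functions.
\end{proof}

\begin{theorem}\label{C2}
If $p>0$, then $U$ is $C_2$-cofinite.
\end{theorem}
\begin{proof}
Suppose not, and use the objects constructed above. For bounded Borel $F$ define linear functionals on the $*$-algebra $\cP_+\otimes\cP_-$ by
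\[
\varphi_E^F(e\otimes b)=\la b^*\Omega,EF(\Lambda)e\Omega\ra,\qquad\varphi^F(e\otimes b)=\la b^*\Omega,F(\Lambda)e\Omega\ra .
\]
Inequalities between functionals refer to their values on elements $X^*X$. Proposition \ref{PP} gives $\varphi_E^1\geq p\varphi^1\geq0$. Apply this to $X(q(\Lambda_T)\otimes1)$ for a real polynomial $q$ and let $T\to\infty$. We obtain $\varphi_E^F\geq p\varphi^F\geq0$ for $F=q^2$. By bounded pointwise approximation on the spectrum of $\Lambda$, the same holds for the indicator function $\chi$ of $(0,\infty)$ and for $1-\chi$.

Put $Q=\chi(\Lambda)$. As $Q\Omega\neq0$, there is a largest number $\kappa$ with $\varphi_E^\chi\geq\kappa\varphi^\chi$, and $\kappa\geq p>0$. Write $D^F=\varphi_E^F-\kappa\varphi^F$. Then $D^\chi\geq0$, and
\[
D^\chi(1\otimes b^*b)\leq\varphi_E^1(1\otimes b^*b)=\|b\Omega\|^2 .
\]
By the maximality of $\kappa$ there is $X=\sum_je_j\otimes b_j$ such that, with $e=\sum_je_jb_j$,
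\[
\varphi^\chi(X^*X)=\|Qe\Omega\|^2=1,\qquad D^\chi(X^*X)\leq\kappa^2/4 .
\]
We fix $X$. For $B\in\cP_+$ put $X_B=X(B\otimes1)$. The Cauchy--Schwarz inequality for $D^\chi$, applied to $1\otimes b$ and $X_B$, gives
\begin{equation}\label{CS}
\Bigl|\sum_j\la b_j^*b\Omega,EQe_jB\Omega\ra-\kappa\la b\Omega,QeB\Omega\ra\Bigr|\leq\|b\Omega\|\,D^\chi(X_B^*X_B)^{1/2}.
\end{equation}

Before passing to the limit in $N$, Lemma \ref{bounds} (1) and $[E,H]=0$ give
\[
\|b_jE\xi\|^2\leq\|E\xi\|\,\|b_j^*b_jE\xi\|\leq C\|E\xi\|\,\|H^m\xi\|,
\]
where $C$ and $m$ depend only on $X$. Take $\xi=e_jBq(\Lambda_T)\psi$, and let $N\to\infty$, then $T\to\infty$, then $q\to\chi$. This bounds each summand in \eqref{CS}. Since the vectors $b\Omega$ with $b\in\cP_-$ are dense in $\cH$, we obtain
\begin{equation}\label{key}
\kappa\|QeB\Omega\|\leq D^\chi(X_B^*X_B)^{1/2}+C\sum_j\|EQe_jB\Omega\|^{1/2}\|QH^me_jB\Omega\|^{1/2}.
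\end{equation}

By averaging translates of $e_j$ against a function with compactly supported Fourier transform, we write $e_j=e_j'+e_j''$. Here $e_j'\in\cP$ changes $K$ by at most some number $R$, and we can arrange that
\begin{equation}\label{small}
C\sum_j\|e_j''\Omega\|^{1/2}\|H^me_j\Omega\|^{1/2}<\kappa/2 .
\end{equation}
Choose $k$ with $k\delta>R$. For a real polynomial $q$, apply \eqref{key} to
\[
B=\alpha_{r_1}(a)\cdots\alpha_{r_k}(a)\,q(\Lambda_T)
\]
and let $T\to\infty$. The vector $Qe_j'B\Omega$ converges to a vector of $\cH$ in the subspace $P\leq R-k\delta<0$. By Lemma \ref{ground} (2) this limit is killed by $E$. So we may replace $\|EQe_jB\Omega\|$ in \eqref{key} by $\|Qe_j''B\Omega\|$.

Now average $r_k$ over $[T_k,2T_k]$ and let $T_k\to\infty$. Do the same in turn with $r_{k-1},\dots,r_1$. The errors from treating $B$ as an element of $\cP_+$ disappear. By Lemma \ref{infinity}, the mean of $B^*bB\Omega$ is $F(\Lambda)b\Omega$ for every fixed $b\in\tP$, where $F(\lambda)=\lambda^kq(\lambda)^2$. Taking quadratic means in \eqref{key}, with the inequalities of Minkowski and Cauchy--Schwarz, we get
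\[
\kappa\|F(\Lambda)^{1/2}e\Omega\|\leq D^F(X^*X)^{1/2}+C\sum_j\|F(\Lambda)^{1/2}e_j''\Omega\|^{1/2}\|F(\Lambda)^{1/2}H^me_j\Omega\|^{1/2}.
\]
Since $\Lambda$ is bounded, we can choose polynomials $q$ for which $F\to\chi$ boundedly and pointwise on its spectrum. In the limit the left side is $\kappa$. By the choice of $X$ and \eqref{small}, the right side is less than $\kappa$. This is a contradiction.
\end{proof}

\section{Rationality of $U$}\label{rational}
In this section we finish the proof of Theorem \ref{main}. We begin with the two algebraic implications.

\begin{lemma}\label{easy}
In Theorem \ref{main}, {\rm(2)} implies {\rm(3)}, and {\rm(3)} implies {\rm(4)}.
\end{lemma}
\begin{proof}
If $U$ is $C_2$-cofinite, it has finitely many irreducible modules, and each is $C_2$-cofinite \cite{ABD}. Each occurs in $V$ with finite multiplicity, because the weight spaces of $V$ are finite dimensional. This gives (3).

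Assume (3), and let $F$ be a finite dimensional graded complement of the span in (3). Then $V$ is spanned by the vectors $u^1(-n_1)\cdots u^r(-n_r)f$ with $n_j\geq1$ and homogeneous $u^j\in U$, $f\in F$. Let $\mathcal F_k$ be the span of those with $\sum\wt u^j+\wt f\leq k$. Then $V_k\subset\mathcal F_k$.

Take such a vector and put $u=u^1(-n_1)\cdots u^r(-n_r)\1$. By the formula for normally ordered products, the vector differs from $u(-1)f$ by terms in which at least one mode $u^j(n)$ with $n\geq0$ acts on $f$ before all negative modes. These terms lie in $\mathcal F_{k-1}$. By induction on $k$, the vectors $u(-1)f$ span $V$. Hence $Z_V\leq(\dim F)Z_U$.
\end{proof}

\begin{proposition}\label{dimension}
If $U$ is $C_2$-cofinite, then $\dim_{\mathcal C}V>0$.
\end{proposition}
\begin{proof}
By Lemma \ref{easy} we have $p>0$, so Section \ref{thermal} applies. Let $T=V\boxtimes V$ in $\mathcal C$, with canonical intertwining operator $\cY$. The morphism $\ev:T\to U$ corresponding to $EY$ is a nondegenerate pairing. By Theorem \ref{quoteU} (1) it has a coevaluation $\coev:U\to T$. As $V$ is a commutative algebra with trivial twist, $\dim_{\mathcal C}V=\ev\circ\coev$.

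By the associativity of intertwining operators, there is an intertwining operator $\cZ$ of type $\binom V{T\ V}$ with
\begin{equation}\label{assoc}
f(y):=\la v_3^\dagger,Y(v_1,1)EY(v_2,y)v_4\ra=\la v_3^\dagger,\cZ(\cY(v_1,1-y)v_2,y)v_4\ra
\end{equation}
for $\frac12<y<1$. The function $f$ continues analytically to $\C\setminus(\{0\}\cup[1,\infty))$. The duality identities say that $\cZ(\coev(\1),y)$ is the identity. They also show that $\cZ(t,\cdot)=0$ only for $t=0$. Indeed, such $t$ form a submodule $T'$, and the restriction of $\cZ$ corresponds to the inclusion under $\Hom(T'\boxtimes V,V)\cong\Hom(T',T)$.

Let the $v_j$ be homogeneous of weights $h_j$, with $v_1$ and $v_2$ quasi-primary. Up to a power of $y$, the function $f(y)$ equals $\la Y(v_1^\dagger,\sqrt y)v_3^\dagger,EY(v_2,\sqrt y)v_4\ra$. The squared norms of the two vectors, before applying $E$, are rational in $y$ with poles of orders at most $2h_1$ and $2h_2$ at $1$. Hence $f(y)=O((1-y)^{-h_1-h_2})$ as $y\to1$.

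The weights of $T$ are rational \cite{Mi1}, and $\cZ$ detects the most singular term of $\cY$ in \eqref{assoc}. Therefore
\[
z^{h_1+h_2}\cY(v_1,z)v_2=t+(\text{terms with positive powers of }z),\qquad L_0t=0 .
\]
The coefficients of these series and their images under the powers of $L_{-1}$ span $T$. So $T$ has no negative weights.

We claim that $L_{-1}t=0$. Let $v_3,v_4$ also be quasi-primary. Let $\Gamma(z_1,z_2,z_3,z_4)$ be the vacuum correlation function of the $Y(v_j,z_j)$ with $E$ separating the pair $(1,3)$ from the pair $(2,4)$. We take $z_1,z_3$ in the right half-plane and $z_2,z_4$ in the left half-plane. With $z_{jk}=z_j-z_k$, M\"obius covariance gives
\[
\Gamma=z_{12}^{-h_1-h_2}z_{34}^{-h_3-h_4}\Bigl(\frac{z_{24}}{z_{14}}\Bigr)^{h_1-h_2}\Bigl(\frac{z_{14}}{z_{13}}\Bigr)^{h_3-h_4}F(y),\qquad y=\frac{z_{24}z_{13}}{z_{14}z_{23}}\notin[1,\infty),
\]
where $F(y)=\pm y^{h_2-h_1}(1-y)^{h_1+h_2}f(y)$. By \eqref{assoc}, $F$ has the limit $F(1)=\pm\la v_3^\dagger,\cZ(t,1)v_4\ra$ at $1$.

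Take $z_1,z_2$ above the real axis and $z_3,z_4$ below it. In the coordinate $z=e^\tau$, Remark \ref{positive} says that
\[
r\longmapsto e^{r(h_1+h_2)}\Gamma(e^rz_1,e^rz_2,z_3,z_4)
\]
is a matrix coefficient of a one-parameter unitary group. By the mean ergodic theorem its limits at $r=\pm\infty$ are equal, that is,
\[
F(1)(z_2/z_1)^{h_1-h_2}=F(1)(z_4/z_3)^{h_3-h_4}.
\]
So $F(1)=0$ unless $h_3=h_4$, and $\la v_3^\dagger,\cZ(t,y)v_4\ra=\pm F(1)y^{h_3-h_4}$ is constant. The field of the quasi-primary vector $L_{-1}t$ thus has zero matrix coefficients between quasi-primary vectors. By M\"obius covariance it vanishes, which proves the claim. By \cite{Li}, $t$ is the image of $\1$ under a morphism $U\to T$.

Write $V$ as an orthogonal sum of irreducible $U$-modules $V^i$. Then $\ev$ puts $V^i$ in duality with $\Theta V^i$. So $\coev=\sum\coev_i$, where $\coev_i$ spans $\Hom(U,V^i\boxtimes\Theta V^i)$. Let $v\in V^i$ be a unit vector of lowest weight $h$, and take $v_1=v_4=v$ and $v_2=v_3=v^\dagger$. Then $t=\lambda_i\coev_i(\1)$ for a scalar $\lambda_i$. Since $\ev(t)=v_hv^\dagger=\1$, we have $\lambda_i\ev\circ\coev_i=1$. On the other hand, \eqref{assoc} gives
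\[
\lambda_i=\lim_{y\to1}(1-y)^{2h}\sum_ny^{-n-h}\|E(v^\dagger)_nv\|^2\geq0 .
\]
Hence every $\ev\circ\coev_i$ is positive, and so is their sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Conditions (2), (3) and (4) are equivalent by Lemma \ref{easy} and Theorem \ref{C2}. Clearly (1) implies (2). The converse follows from Proposition \ref{dimension} and Theorem \ref{quoteU}, since $E$ makes $U$ a direct summand of $V$.
\end{proof}

\section{Commutants and fixed points}\label{appl}
In this section we verify condition (4) in the two classical cases. For commutants we use the transformation law of branching functions, as in \cite{KW}.

\begin{proof}[Proof of Theorem \ref{coset}]
Let $W$ be a strongly rational unitary subalgebra of $V$ and $W^c$ its commutant. Both have their own Virasoro elements, and $W\otimes W^c$ is a unitary subalgebra of $V$ containing $\omega$ \cite[Section 5]{CKLW}. Let $W^0=W,W^1,\dots$ be the irreducible $W$-modules. Let $b_{ij}(s)$ be the character of the $W^c$-module $\Hom_W(W^j,M^i)$ at $q=e^{-2\pi s}$, including the factor $q^{-(c-c_W)/24}$. For $v\in W$,
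\[
\Tr_{M^i}v_0q^{L_0-c/24}=\sum_jb_{ij}(s)\Tr_{W^j}v_0q^{L_0-c_W/24}.
\]
For small $q$ the traces on the right are linearly independent functionals of $v$. This is seen by evaluating them on lifts of the primitive central idempotents of Zhu's algebra of $W$. Applying Theorem \ref{quoteV} (1) to $V$ and to $W$, we obtain for small $s$
\[
b_{00}(s)=\sum_{i,j}S^V_{0i}S^W_{0j}\,b_{ij}(1/s).
\]
By Theorem \ref{quoteV}, $S^V_{0i}=\lim_{s\to0}e^{-\pi c/12s}\Tr_{M^i}e^{-2\pi sL_0}\geq0$, and likewise for $W$. So every term is nonnegative. Keeping only $i=j=0$ gives
\[
\liminf_{s\to0}\frac{Z_W(s)Z_{W^c}(s)}{Z_V(s)}\geq(S^W_{00})^2>0 .
\]
By Theorem \ref{main}, $W\otimes W^c$ is strongly rational.

The $C_2$-quotient of $W\otimes W^c$ is the tensor product of those of the factors, so $W^c$ is $C_2$-cofinite. If $M$ is a $\Z_{\geq0}$-graded weak $W^c$-module, then $W\otimes M$ is completely reducible. Since $W$ is simple, the submodules of $W\otimes M$ are the $W\otimes M'$ with $M'$ a submodule of $M$. Hence $M$ is completely reducible.
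\end{proof}

\begin{corollary}
Let $V$ be the simple affine vertex operator algebra of a semisimple Lie algebra $\mathfrak g$ at positive integral levels, and let $\mathfrak h\subset\mathfrak g$ be a semisimple subalgebra. Then the commutant of $\mathfrak h$ in $V$ is strongly rational. In particular, the commutant of $L_{k+l}(\mathfrak g)$ in $L_k(\mathfrak g)\otimes L_l(\mathfrak g)$ is strongly rational for every simple $\mathfrak g$ and all integers $k,l\geq1$.
\end{corollary}
\begin{proof}
Define the unitary structure of $V$ by a compact real form of $\mathfrak g$ containing one of $\mathfrak h$. Then $\mathfrak h$ generates a unitary subalgebra, which is simple affine of positive integral levels. Apply Theorem \ref{coset}.
\end{proof}

We end by recovering the unitary case of \cite{R}, and with it the theorem of \cite{A}.

\begin{corollary}
If $G$ is a finite group of unitary automorphisms of $V$, then $V^G$ has density $1/|G|$ and is strongly rational. In particular $V_L^+$ is strongly rational for every positive definite even lattice $L$.
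\end{corollary}
\begin{proof}
Let $1\neq g\in G$, and let $\lambda$ be a limit point of $\Tr(g\rho)$ as $s\to0$. For symbols $a,b$ we have
\[
\Tr(g\rho^{1/2}a_s\rho^{1/2}b_s)=\Tr(g\rho^{1/2}b_s\rho^{1/2}(ga)_s).
\]
Lemma \ref{traces} (1), whose proof does not use $p>0$, gives $\lambda\la\1,b^-(a-ga)^+\1\ra=0$. The vectors $(b^-)^*\1$ are dense and $g\neq1$, so $\lambda=0$. Hence
\[
Z_{V^G}/Z_V=|G|^{-1}\sum_{g\in G}\Tr(g\rho)\longrightarrow1/|G|,
\]
and Theorem \ref{main} applies. The algebra $V_L$ and the standard lift of $-1$ are unitary \cite{DL}.
\end{proof}

\end{document}
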